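\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\cork}{cork}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\title{Torsion cycles on abelian varieties over $p$-adic fields\\ and Lubin-Tate extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

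\begin{document}
\maketitle

\begin{abstract}
The finiteness theorems of Mattuck, Imai and Ozeki for torsion points do not extend to cycles of higher codimension. We prove that almost every abelian variety of dimension $g\ge 3$ with good reduction over a $p$-adic field has infinite torsion in each of $\CH^2,\dots,\CH^g$. Over a Lubin-Tate extension, the $p$-primary torsion has infinite corank as soon as the $p$-rank is positive.
\end{abstract}

\section{Introduction}

Let $K$ be a $p$-adic field, that is, a finite extension of $\Q_p$, and let $A$ be an abelian variety of dimension $g$ over $K$. If $L/K$ is algebraic, the torsion subgroup of the Chow group $\CH^1(A_L)$ is $A^\vee(L)_{\tor}$, where $A^\vee$ is the dual of $A$. Much is known about this group. It is finite for $L=K$ by Mattuck \cite{Ma}. For $A$ with potential good reduction, it is finite for $L=K(\mu_{p^\infty})$ by Imai \cite{Im}, and for $L=K(K^{1/p^\infty})$ by Kubo and Taguchi \cite{KT}. Ozeki \cite{Oz} proved the same for $L=Kk_\pi$, where $k_\pi$ is the Lubin-Tate extension attached to a uniformizer $\pi$ of a $p$-adic field $k$, provided that the norm of $\pi$ avoids certain Weil numbers.

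The last two papers also prove vanishing theorems for the Galois invariants of \'etale cohomology in higher degree. Over number fields, R\"ossler and Szamuely \cite{RSz} used results of this kind to study torsion in Chow groups. This suggests the following.

\begin{question}
Let $L$ be $K$ or $Kk_\pi$, and suppose that $A(L)_{\tor}$ is finite. Is $\CH^j(A_L)_{\tor}$ finite, at least for codimension two ($j=2$) and for zero-cycles ($j=g$)?
\end{question}

\noindent
For a product of two elliptic curves with good reduction, Spiess \cite{Sp} showed that the prime-to-$p$ torsion of $\CH_0$ is finite. In the other direction, Rosenschon and Srinivas \cite{RoS} found infinite torsion in the group of one-cycles of a fourfold over a $p$-adic field. Infinite torsion in $\CH_0$ was found on certain surfaces in $\mathbb{P}^3$, by Asakura and Saito \cite{AS} for the prime-to-$p$ part and by Asakura \cite{As} for the $p$-part. We know of no earlier abelian variety over a $p$-adic field with infinite torsion in $\CH^2$ or in $\CH_0$.

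We show here that the answer is negative for almost all abelian varieties of dimension at least three with good reduction. The \emph{$\ell$-corank} $\cork_\ell M$ of an abelian group $M$ is the supremum of the $r$ such that $M$ contains $(\Q_\ell/\Z_\ell)^r$. Let $f=f(A)$ be the sum of the toric rank and of the $p$-rank of the abelian part in the semi-stable reduction of $A$ over a finite extension of $K$. We call $A$ \emph{generic} if its moduli have the largest possible transcendence degree (Definition \ref{generic}). The principally polarized lifts of a given principally polarized abelian variety over the residue field are generic outside a set of measure zero. The Jacobian of a plane quartic with algebraically independent coefficients is an example.

\begin{theorem}\label{good}
Let $A$ be a generic abelian variety of dimension $g\ge 3$ over $K$ with good reduction. Let $\rho$ be the rank of the Picard group of its reduction; one has $\rho\ge g$.

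\noindent
{\rm (1)} For every prime $\ell\ne p$, the group $\CH^2(A)[\ell^\infty]$ is the direct sum of $(\Q_\ell/\Z_\ell)^{\rho-1}$ and a finite group.

\noindent
{\rm (2)} For $2\le j\le g$ and $\ell\neq p$, we have
$$
\cork_\ell \CH^j(A)\ge \rho-1,\qquad \cork_p\CH^j(A)\ge \frac{f(f-1)}{2}\,[K:\Q_p].
$$
In particular, $\CH^j(A)$ contains $(\Q/\Z)^{g-1}$ if the reduction is ordinary.
\end{theorem}

\noindent
By Mattuck's theorem, the zero-cycles obtained in this way lie in the Albanese kernel. The next result allows any reduction. It shows that the $p$-corank grows linearly with the degree, and that the cycles survive in $p$-adic Lie towers.

\begin{theorem}\label{tower}
Let $A$ be a generic abelian variety of dimension $g\ge3$ over $K$, and let $2\le j\le g$.

\noindent
{\rm (1)} We have $\cork_p\CH^j(A)\ge \bigl(\tfrac12 f(4g-f-1)-1\bigr)[K:\Q_p]-9g^4$.

\noindent
{\rm (2)} Let $L$ be an infinite Galois extension of a finite extension of $K$ whose Galois group is a $p$-adic Lie group, for instance $L=Kk_\pi$. If $f>0$, then $\cork_p\CH^j(A_L)=\infty$. If $A$ has good reduction, then $\cork_\ell\CH^j(A_L)\ge g-1$ for all $\ell\ne p$.
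\end{theorem}

\noindent
Thus, for such an $A$ with semi-stable reduction, $\CH^j(A_{Kk_\pi})_{\tor}$ is infinite for every choice of $k$ and $\pi$.

The method also applies to products of curves. Raskind and Spiess \cite{RS} proved that the Albanese kernel of a product of pointed curves with good ordinary reduction is the sum of a finite group and a divisible group. By the following theorem, this divisible group usually has torsion.

\begin{theorem}\label{curves}
Let $(C_1,C_2)$ be a generic pair of curves of genus at least $2$ over $K$. Suppose that their Jacobians have good reductions $J_{1,0}$ and $J_{2,0}$, of $p$-ranks $f_1$ and $f_2$. Then, for $\ell\neq p$,
$$
\cork_\ell\CH_0(C_1\times C_2)=\mathrm{rank}\,\Hom(J_{1,0},J_{2,0}),\qquad
\cork_p\CH_0(C_1\times C_2)\ge f_1f_2[K:\Q_p].
$$
\end{theorem}

These results do not settle the Question completely. They say nothing about abelian varieties definable over $\overline{\Q}$, for which Beilinson's conjectures point to finiteness. We also obtain only lower bounds for the $p$-corank, and none when $f=0$.

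The plan of the proof is that of Asakura and Saito \cite{AS}: one produces many motivic classes with finite coefficients, and shows that they do not come from $\CH^2(A,1)$. For $\ell\ne p$ we produce them from a theorem of Saito and Sato \cite{SS} and the Fourier transform. For $\ell=p$ we multiply norm-compatible points of $A^\vee$ by torsion points, on the model of Soul\'e's cyclotomic elements \cite{So}. The second step uses the infinitesimal method of Green and Voisin (cf.\ \cite{Gr}), and Kostant's theorem \cite{Ko} for the linear algebra. Related computations for curves and Jacobians over $\C$ are due to Collino \cite{Co} and to Green and Griffiths \cite{GG}.

\vspace{4mm}
\noindent
{\bf Notation :}
We write $G_K$ for the absolute Galois group of $K$, $\cO_K$ for its integer ring, and $\overline A=A_{\overline K}$. Motivic cohomology is denoted by $H^i_M$; thus $H^3_M(X,\Z(2))=\CH^2(X,1)$. Other cohomology groups of schemes are \'etale. For an abelian group $M$ we put $V_\ell M=\Hom(\Q_\ell/\Z_\ell,M)\otimes\Q$, a space of dimension $\cork_\ell M$. The Hodge-Tate weight of $\Q_p(1)$ is $1$.

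\section{Proofs of main theorems}

We first fix the objects which appear in the proofs. Let $\ell$ be any prime.

\begin{definition}\label{generic}
An abelian variety of dimension $g$ over $K$ is \emph{generic} if, over $\overline K$, it does not descend to a field of transcendence degree less than $g(g+1)/2$ over $\Q$. For a pair of smooth projective geometrically connected curves of genera $g_1,g_2\ge2$, we use the same definition with the number $3g_1+3g_2-6$. In both cases this says that the moduli point is a generic point of the moduli space over $\Q$. The condition is preserved by finite extensions of $K$.
\end{definition}

We treat two cases at once. In each of them we single out a quotient $W$ of $H^2(\overline A,\Q_\ell(2))$.
\begin{itemize}
\item[(I)] $A$ is generic of dimension $g\ge 3$, $\theta$ is a symmetric ample class on $A$, and $W$ is the quotient by $\Q_\ell(1)\theta$.
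\item[(II)] $A=J_1\times J_2$ is the product of the Jacobians of a generic pair of curves, and $W$ is the K\"unneth component $H^1(\overline J_1,\Q_\ell(1))\otimes H^1(\overline J_2,\Q_\ell(1))$.
\end{itemize}

Let $h\colon\cA\to U$ be an abelian scheme. The operator $[2]^*$ acts on $R^bh_*$ as $2^b$. Hence $[2]^*-8$ sends $H^3(\cA,\Z/\ell^n(2))$ into the first step of the Leray filtration, and we get a homomorphism
\begin{equation}\label{psi}
H^3(\cA,\Z/\ell^n(2))\longrightarrow H^1(U,R^2h_*\Z/\ell^n(2))
\end{equation}
which commutes with base change. The same construction applies to other coefficients and to singular cohomology. For $U=\mathrm{Spec}\,K$, the eigenspaces of $[2]^*$ give a decomposition
\begin{equation}\label{split}
H^3(A,\Q_\ell(2))=\bigoplus_{b=1}^{3}H^{3-b}(K,H^b(\overline A,\Q_\ell(2))).
\end{equation}

\begin{definition}
(1) We denote by $\psi$ any of the maps obtained from \eqref{psi} by passing to the limit and projecting to $W$. It satisfies $\psi\circ[2]^*=4\psi$. On \eqref{split}, it is $-4$ times the natural projection to $H^1(K,W)$.

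\noindent
(2) We put $N=N(A)=\bigl(\varprojlim_n H^3_M(A,\Z/\ell^n(2))\bigr)\otimes\Q$. We let $R=R(A)$ be the $\Q_\ell$-span of the image of $\CH^2(A,1)$ in $H^3(A,\Q_\ell(2))$.

\noindent
(3) For $\ell=p$, put $T=H^1(\overline A,\Z_p(1))=T_p(A^\vee)$ and $V=T\otimes\Q$, so that $H^2(\overline A,\Q_p(2))=\bigwedge^2V$. Let $V^+\subset V$ be the subspace which comes from the multiplicative part of the $p$-divisible group of the semi-stable model of $A^\vee$ over a finite Galois extension. It is $G_K$-stable of dimension $f$, and an open subgroup of the inertia group acts on it by the cyclotomic character. Put $T^+=T\cap V^+$. Let $W^{++}\subset W^+$ be the images of $V^+\otimes V^+$ and $V^+\otimes V$ in $W$.
\end{definition}

By the Merkurjev-Suslin theorem (\cite{MS}, \cite{SV}), $H^3_M(A,\Z/\ell^n(2))$ injects into the finite group $H^3(A,\Z/\ell^n(2))$. So $N$ is a subspace of $H^3(A,\Q_\ell(2))$, and all the groups in the exact sequence
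\begin{equation}\label{coef}
0\to \CH^2(A,1)/\ell^n\to H^3_M(A,\Z/\ell^n(2))\to \CH^2(A)[\ell^n]\to0
\end{equation}
are finite. It follows that $\CH^2(A)[\ell^\infty]$ is cofinitely generated. The inverse limit of \eqref{coef} gives
\begin{equation}\label{NR}
V_\ell\CH^2(A)\simeq N/R,
\end{equation}
compatibly with endomorphisms of $A$. Our results all follow from the next theorem.

\begin{theorem}\label{key}
In both cases {\rm (I)} and {\rm (II)}, the following hold.

\noindent
{\rm (1)} We have $\psi(R)=0$ for every $\ell$.

\noindent
{\rm (2)} If $A$ has good reduction $A_0$ and $\ell\ne p$, then $N=H^3(A,\Q_\ell(2))=H^1(K,H^2(\overline A,\Q_\ell(2)))$. The dimension of this space is $\rho=\mathrm{rank}\,\Pic(A_0)$.

\noindent
{\rm (3)} If $\ell=p$, then $\dim\psi(N)\ge[K:\Q_p]\dim W^+-9g^4$. If moreover $A$ has good reduction, then $\dim\psi(N)\ge[K:\Q_p]\dim W^{++}$.
\end{theorem}

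\subsection{Proof of Theorem \ref{key}}

The first two lemmas are over $\C$. Let $U$ be a smooth connected complex variety. In case (I), let $h\colon\cA\to U$ be an abelian scheme of relative dimension $g\ge3$ with a relatively ample class $\theta$. In case (II), let it be the product of the Jacobians of two families of curves of genus at least $2$. Assume that the map from $U$ to the moduli stack of polarized abelian varieties, resp.\ of pairs of curves, is smooth.

Let $\cH^b$ be the relative de Rham cohomology of $\cA$, with its Hodge filtration $F$ and its connection $\nabla$. Let $\cP\subset\cH^2$ be the primitive part in case (I), and the mixed K\"unneth component in case (II). We use the analytic topology.

\begin{lemma}\label{koszul}
The sequence of sheaves
$
0\to F^2\cP\xrightarrow{\nabla}\Omega^1_U\otimes F^1\cP\xrightarrow{\nabla}\Omega^2_U\otimes\cP
$
is exact.
\end{lemma}

\begin{proof}
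This is the beginning of the step $F^2$ of the filtered de Rham complex of $\cP$. The graded pieces of that complex are complexes of vector bundles with linear differentials. So it is enough to show that the fibers of the pieces $\mathrm{gr}^r$ with $r\ge2$ have no cohomology in degrees $0$ and $1$.

Fix a point of $U$. Let $\mathfrak t$ be the tangent space and $P=\bigoplus P^{a,2-a}$ the fiber of $\mathrm{gr}\,\cP$. The abelian Lie algebra $\mathfrak t$ acts on $P$ through the Kodaira-Spencer map. The sum of the fibers of the $\mathrm{gr}^r$ is the standard complex computing $H^*(\mathfrak t,P)$. The term $P^{a,2-a}\otimes\bigwedge^i\mathfrak t^*$ belongs to $\mathrm{gr}^{a+i}$, and we call $a+i$ its \emph{level}. We must show that $H^0(\mathfrak t,P)$ and $H^1(\mathfrak t,P)$ have level at most $1$. We shall see that $H^i$ has level $i$ for $i=0,1$. By the K\"unneth formula, this property passes to external tensor products. In particular it is unaffected by a summand of $\mathfrak t$ which acts trivially.

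In case (I), we may therefore replace $\mathfrak t$ by the space $\fu$ of symmetric maps $H^{1,0}\to H^{0,1}$. This is the nilradical of the Siegel parabolic subalgebra of $\mathfrak{sp}(H^{1,0}\oplus H^{0,1})$. Let $e_1,\dots,e_g$ be the weights of $H^{0,1}$. The roots of $\fu$ are the $e_i+e_j$, and $P$ is the irreducible representation of highest weight $\lambda=e_1+e_2$. Let $\delta=(g,\dots,1)$, and let $s$ be the reflection in $2e_g$. By Kostant's theorem \cite[Theorem 5.14]{Ko}, $H^0(\fu,P)$ and $H^1(\fu,P)$ are irreducible $\mathfrak{gl}_g$-modules of highest weights $\lambda$ and $s(\lambda+\delta)-\delta$. Since $g\ge 3$, the second weight is $e_1+e_2-2e_g$. The coordinates of these two weights add up to $2$ and to $0$. On a cochain of level $r$, the coordinates of any weight add up to $2-2r$. Hence the two levels are $0$ and $1$.

In case (II), it is enough to treat $\mathfrak t=H^1(C,T_C)$ acting on $H^{1,0}(C)\oplus H^{0,1}(C)$, for one curve $C$ of genus at least $2$. Choose a local parameter at each $x\in C$. Let $e_x\in H^{0,1}=(H^{1,0})^*$ and $u_x\in\mathfrak t=H^0(C,\omega_C^2)^*$ be the evaluations at $x$. The $u_x$ span $\mathfrak t$, and $u_x\cdot\omega=\omega(x)e_x$ for $\omega\in H^{1,0}$. So no non-zero $\omega$ is invariant, and $H^0$ has level $0$. A $1$-cocycle of level $2$ is a linear map $c\colon\mathfrak t\to H^{1,0}$ such that
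$$
c(u_y)(x)\,e_x=c(u_x)(y)\,e_y\qquad(x,y\in C).
$$
For fixed $y$, the vectors $e_x$ and $e_y$ are independent for all but finitely many $x$. Thus $c(u_y)=0$ for all $y$, and $c=0$.
\end{proof}

\begin{lemma}\label{betti}
The map $\psi$ kills the class in $H^3(\cA(\C),\C)$ of any element of $\CH^2(\cA,1)$.
\end{lemma}

\begin{proof}
The cycle class factors through Deligne cohomology \cite{Bl}. So it comes from an element $c$ of the hypercohomology group $\mathbb H^3(\cA,\Omega_{\cA}^{\ge2})$.

Filtering forms by their degree along $U$ gives the Katz-Oda spectral sequence \cite{KO}
$$
E_1^{a,b}=\Omega_U^a\otimes F^{2-a}\cH^b\ \Longrightarrow\ R^{a+b}h_*\Omega_{\cA}^{\ge2},\qquad d_1=\nabla.
$$
The operator $[2]^*$ acts on the row $b$ as $2^b$. Hence the sheaves $R^th_*\Omega_{\cA}^{\ge2}$ and the group $\mathbb H^3(\cA,\Omega_{\cA}^{\ge2})$ are sums of generalized eigenspaces of $[2]^*$. We mark the part with eigenvalue $4$ by a subscript. Then $(R^th_*\Omega_{\cA}^{\ge 2})_4$ is the cohomology sheaf in degree $t-2$ of the row $b=2$. Since $\psi\circ[2]^*=4\psi$, we have $\psi(c)=\psi(c_4)$.

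In case (I), we have $\cH^2=\cP\oplus\cO_U\theta$. By Lemma \ref{koszul}, $(R^th_*\Omega_{\cA}^{\ge2})_4$ vanishes for $t\le2$, and for $t=3$ it is the sheaf of the $\eta\otimes\theta$ with $\eta$ a closed $1$-form. By the Leray spectral sequence, $c_4$ is determined by a global section $\eta\otimes\theta$ of this sheaf. We may view $\eta$ in $\mathbb H^1(U,\Omega_U^{\ge1})$ and $\theta$ in $\mathbb H^2(\cA,\Omega_{\cA}^{\ge1})$, and then $c_4=\pm(h^*\eta\cup\theta)_4$. The class $h^*\eta\cup\theta$ is killed by $\psi$, because $\theta$ vanishes in $W$.

In case (II), the automorphism $\sigma=(-1,1)$ of $\cA$ acts as $-1$ on $W$. So we may also replace $c_4$ by its component on which $\sigma^*=-1$. The $(-1)$-eigenspace of $\sigma^*$ on $\cH^2$ is $\cP$. By Lemma \ref{koszul}, the corresponding part of $(R^th_*\Omega_{\cA}^{\ge2})_4$ vanishes for $t\le3$. So this component is zero.
\end{proof}

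The next two lemmas construct elements of $N$. They hold for any abelian variety $A$ over $K$ of dimension $g\ge2$.

\begin{lemma}\label{boundary}
Suppose that $A$ has good reduction $A_0$ and that $\ell\neq p$. Then $\dim N\ge\mathrm{rank}\,\Pic(A_0)$.
\end{lemma}

\begin{proof}
Let $\cA$ be the abelian scheme over $\cO_K$ which extends $A$, and $i\colon A_0\to\cA$ the inclusion. The localization sequence \cite{Le} gives an exact sequence
\begin{equation}\label{loc}
H^3_M(A,\Z/\ell^n(2))\xrightarrow{\ \partial\ }\Pic(A_0)/\ell^n\xrightarrow{\ i_*\ }\CH^2(\cA)/\ell^n.
\end{equation}
Saito and Sato \cite{SS} proved that, for a smooth projective $\cO_K$-scheme $\mathcal X$ of relative dimension $g$, the cycle map $\CH^g(\mathcal X)/\ell^n\to H^{2g}(\mathcal X,\Z/\ell^n(g))$ is bijective. By proper base change, $i^*$ is therefore injective on $\CH^g(\cA)/\ell^n$. As $A_0$ is a principal divisor, $i^*i_*=0$. Thus
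\begin{equation}\label{div}
i_*\CH^{g-1}(A_0)\subset\ell^n\CH^g(\cA).
\end{equation}

Let $\theta$ be an ample class on $\cA$ and $m$ the addition map. Put $\Theta=(m^*\theta-p_1^*\theta-p_2^*\theta)^2$ in $\CH^2(\cA\times_{\cO_K}\cA)$. This correspondence maps $\CH^g(\cA)$ to $\CH^2(\cA)$ and $\CH^{g-1}(A_0)$ to $\Pic(A_0)$, and it commutes with $i_*$. By \eqref{loc} and \eqref{div}, the image of $\partial$ contains the classes $\Theta_*(\theta^{g-2}D)$ for all $D\in\Pic(A_0)$.

On the geometric $\ell$-adic cohomology of $A_0$, the map $\theta^{g-2}\colon H^2\to H^{2g-2}$ is bijective. So is $\Theta_*\colon H^{2g-2}\to H^2$, since $\Theta$ is the square of a non-degenerate tensor in $H^1\otimes H^1$. The group $\Pic(A_0)$ is finitely generated, and it injects into $H^2$ modulo torsion. Hence the classes $\Theta_*(\theta^{g-2}D)$ form a subgroup of finite index in $\Pic(A_0)$. So the cokernel of $\partial$ has order bounded independently of $n$. Taking the limit of these maps of finite groups, we obtain a surjection $N\to\Pic(A_0)\otimes\Q_\ell$.
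\end{proof}

We shall use the following bound twice. Let $G$ be a compact $p$-adic Lie group and $D$ a cofinitely generated $p$-primary discrete $G$-module. Then $H^1(G,D)$ is cofinitely generated and
\begin{equation}\label{Lie}
\cork_pH^1(G,D)\le\dim G\cdot\cork_pD.
\end{equation}
Indeed, $G$ has an open subgroup with $\dim G$ topological generators, and a cocycle is determined by its values on generators.

\begin{lemma}\label{soule}
Let $\ell=p$, and regard $H^1(K,\bigwedge^2V)$ as a summand of $H^3(A,\Q_p(2))$ by \eqref{split}. Then $N$ contains the image of $H^1(K,V^+\otimes V^+)$. It also contains the image of a subspace of $H^1(K,V^+\otimes V)$ of codimension at most $8g^4$.
\end{lemma}

\begin{proof}
We first claim that, for any finite extension $K'/K$, the image of $H^1(K',T^+)$ in $H^1(K',T)$ lies in the image of the Kummer map on $\varprojlim A^\vee(K')/p^n$. All Hodge-Tate weights of $(V^+)^*(1)$ are zero, so its $H^1_e$ vanishes. By duality \cite[Proposition 3.8]{BK}, we get $H^1(K',V^+)=H^1_g(K',V^+)$. Furthermore, $H^1_g(K',V)$ is spanned by the Kummer image \cite[Example 3.11]{BK}. The quotient of $H^1(K',T)$ by the Kummer image is the Tate module of $H^1(K',A^\vee)$, which has no torsion. The claim follows.

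Let $T'$ be $T^+$ or $T$, with a basis $y_1,\dots,y_s$, and put $M=T^+\otimes T'$. Let $K_n$ be the smallest extension of $K$ over which $T'/p^n$ and $\mu_{p^n}$ are constant, and put $G=\Gal(\bigcup K_n/K)$. Let $S$ be the image of
$$
\varprojlim_n H^1(K_n,M)\longrightarrow H^1(K,M),
$$
where the limit is taken under corestriction. By local Tate duality and inflation-restriction, the Pontryagin dual of $H^1(K,M)/S$ is $H^1(G,D)$, where $D=\Hom(M,\mu_{p^\infty})$. If $T'=T$, then $\dMy last message was cut off, so here is the complete paper from the start.

\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fu}{\mathfrak{u}}
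\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\cork}{cork}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\title{Torsion cycles on abelian varieties over $p$-adic fields\\ and Lubin-Tate extensions}
\author{}
\date{}

\begin{document}
\maketitle

\begin{abstract}
The finiteness theorems of Mattuck, Imai and Ozeki for torsion points do not extend to cycles of higher codimension. We prove that almost every abelian variety of dimension $g\ge 3$ with good reduction over a $p$-adic field has infinite torsion in each of $\CH^2,\dots,\CH^g$. Over a Lubin-Tate extension, the $p$-primary torsion has infinite corank as soon as the $p$-rank is positive.
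\end{abstract}

\section{Introduction}

Let $K$ be a $p$-adic field, that is, a finite extension of $\Q_p$, and let $A$ be an abelian variety of dimension $g$ over $K$. If $L/K$ is algebraic, the torsion subgroup of the Chow group $\CH^1(A_L)$ is $A^\vee(L)_{\tor}$, where $A^\vee$ is the dual of $A$. Much is known about this group. It is finite for $L=K$ by Mattuck \cite{Ma}. For $A$ with potential good reduction, it is finite for $L=K(\mu_{p^\infty})$ by Imai \cite{Im}, and for $L=K(K^{1/p^\infty})$ by Kubo and Taguchi \cite{KT}. Ozeki \cite{Oz} proved the same for $L=Kk_\pi$, where $k_\pi$ is the Lubin-Tate extension attached to a uniformizer $\pi$ of a $p$-adic field $k$, provided that the norm of $\pi$ avoids certain Weil numbers.

The last two papers also prove vanishing theorems for the Galois invariants of \'etale cohomology in higher degree. Over number fields, R\"ossler and Szamuely \cite{RSz} used results of this kind to study torsion in Chow groups. This suggests the following.

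\begin{question}
Let $L$ be $K$ or $Kk_\pi$, and suppose that $A(L)_{\tor}$ is finite. Is $\CH^j(A_L)_{\tor}$ finite, at least for codimension two ($j=2$) and for zero-cycles ($j=g$)?
\end{question}

\noindent
For a product of two elliptic curves with good reduction, Spiess \cite{Sp} showed that the prime-to-$p$ torsion of $\CH_0$ is finite. In the other direction, Rosenschon and Srinivas \cite{RoS} found infinite torsion in the group of one-cycles of a fourfold over a $p$-adic field. Infinite torsion in $\CH_0$ was found on certain surfaces in $\mathbb{P}^3$, by Asakura and Saito \cite{AS} for the prime-to-$p$ part and by Asakura \cite{As} for the $p$-part. We know of no earlier abelian variety over a $p$-adic field with infinite torsion in $\CH^2$ or in $\CH_0$.

We show here that the answer is negative for almost all abelian varieties of dimension at least three with good reduction. The \emph{$\ell$-corank} $\cork_\ell M$ of an abelian group $M$ is the supremum of the $r$ such that $M$ contains $(\Q_\ell/\Z_\ell)^r$. Let $f=f(A)$ be the sum of the toric rank and of the $p$-rank of the abelian part in the semi-stable reduction of $A$ over a finite extension of $K$. We call $A$ \emph{generic} if its moduli have the largest possible transcendence degree (Definition \ref{generic}). The principally polarized lifts of a given principally polarized abelian variety over the residue field are generic outside a set of measure zero. The Jacobian of a plane quartic with algebraically independent coefficients is an example.

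\begin{theorem}\label{good}
Let $A$ be a generic abelian variety of dimension $g\ge 3$ over $K$ with good reduction. Let $\rho$ be the rank of the Picard group of its reduction; one has $\rho\ge g$.

\noindent
{\rm (1)} For every prime $\ell\ne p$, the group $\CH^2(A)[\ell^\infty]$ is the direct sum of $(\Q_\ell/\Z_\ell)^{\rho-1}$ and a finite group.

\noindent
{\rm (2)} For $2\le j\le g$ and $\ell\neq p$, we have
$$
\cork_\ell \CH^j(A)\ge \rho-1,\qquad \cork_p\CH^j(A)\ge \frac{f(f-1)}{2}\,[K:\Q_p].
$$
In particular, $\CH^j(A)$ contains $(\Q/\Z)^{g-1}$ if the reduction is ordinary.
\end{theorem}

\noindent
By Mattuck's theorem, the zero-cycles obtained in this way lie in the Albanese kernel. The next result allows any reduction. It shows that the $p$-corank grows linearly with the degree, and that the cycles survive in $p$-adic Lie towers.

\begin{theorem}\label{tower}
Let $A$ be a generic abelian variety of dimension $g\ge3$ over $K$, and let $2\le j\le g$.

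\noindent
{\rm (1)} We have $\cork_p\CH^j(A)\ge \bigl(\tfrac12 f(4g-f-1)-1\bigr)[K:\Q_p]-9g^4$.

\noindent
{\rm (2)} Let $L$ be an infinite Galois extension of a finite extension of $K$ whose Galois group is a $p$-adic Lie group, for instance $L=Kk_\pi$. If $f>0$, then $\cork_p\CH^j(A_L)=\infty$. If $A$ has good reduction, then $\cork_\ell\CH^j(A_L)\ge g-1$ for all $\ell\ne p$.
\end{theorem}

\noindent
Thus, for such an $A$ with semi-stable reduction, $\CH^j(A_{Kk_\pi})_{\tor}$ is infinite for every choice of $k$ and $\pi$.

The method also applies to products of curves. Raskind and Spiess \cite{RS} proved that the Albanese kernel of a product of pointed curves with good ordinary reduction is the sum of a finite group and a divisible group. By the following theorem, this divisible group usually has torsion.

\begin{theorem}\label{curves}
Let $(C_1,C_2)$ be a generic pair of curves of genus at least $2$ over $K$. Suppose that their Jacobians have good reductions $J_{1,0}$ and $J_{2,0}$, of $p$-ranks $f_1$ and $f_2$. Then, for $\ell\neq p$,
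$$
\cork_\ell\CH_0(C_1\times C_2)=\mathrm{rank}\,\Hom(J_{1,0},J_{2,0}),\qquad
\cork_p\CH_0(C_1\times C_2)\ge f_1f_2[K:\Q_p].
$$
\end{theorem}

These results do not settle the Question completely. They say nothing about abelian varieties definable over $\overline{\Q}$, for which Beilinson's conjectures point to finiteness. We also obtain only lower bounds for the $p$-corank, and none when $f=0$.

The plan of the proof is that of Asakura and Saito \cite{AS}: one produces many motivic classes with finite coefficients, and shows that they do not come from $\CH^2(A,1)$. For $\ell\ne p$ we produce them from a theorem of Saito and Sato \cite{SS} and the Fourier transform. For $\ell=p$ we multiply norm-compatible points of $A^\vee$ by torsion points, on the model of Soul\'e's cyclotomic elements \cite{So}. The second step uses the infinitesimal method of Green and Voisin (cf.\ \cite{Gr}), and Kostant's theorem \cite{Ko} for the linear algebra. Related computations for curves and Jacobians over $\C$ are due to Collino \cite{Co} and to Green and Griffiths \cite{GG}.

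\vspace{4mm}
\noindent
{\bf Notation :}
We write $G_K$ for the absolute Galois group of $K$, $\cO_K$ for its integer ring, and $\overline A=A_{\overline K}$. Motivic cohomology is denoted by $H^i_M$; thus $H^3_M(X,\Z(2))=\CH^2(X,1)$. Other cohomology groups of schemes are \'etale. For an abelian group $M$ we put $V_\ell M=\Hom(\Q_\ell/\Z_\ell,M)\otimes\Q$, a space of dimension $\cork_\ell M$. The Hodge-Tate weight of $\Q_p(1)$ is $1$.

\section{Proofs of main theorems}

We first fix the objects which appear in the proofs. Let $\ell$ be any prime.

\begin{definition}\label{generic}
An abelian variety of dimension $g$ over $K$ is \emph{generic} if, over $\overline K$, it does not descend to a field of transcendence degree less than $g(g+1)/2$ over $\Q$. For a pair of smooth projective geometrically connected curves of genera $g_1,g_2\ge2$, we use the same definition with the number $3g_1+3g_2-6$. In both cases this says that the moduli point is a generic point of the moduli space over $\Q$. The condition is preserved by finite extensions of $K$.
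\end{definition}

We treat two cases at once. In each of them we single out a quotient $W$ of $H^2(\overline A,\Q_\ell(2))$.
\begin{itemize}
\item[(I)] $A$ is generic of dimension $g\ge 3$, $\theta$ is a symmetric ample class on $A$, and $W$ is the quotient by $\Q_\ell(1)\theta$.
\item[(II)] $A=J_1\times J_2$ is the product of the Jacobians of a generic pair of curves, and $W$ is the K\"unneth component $H^1(\overline J_1,\Q_\ell(1))\otimes H^1(\overline J_2,\Q_\ell(1))$.
\end{itemize}

Let $h\colon\cA\to U$ be an abelian scheme. The operator $[2]^*$ acts on $R^bh_*$ as $2^b$. Hence $[2]^*-8$ sends $H^3(\cA,\Z/\ell^n(2))$ into the first step of the Leray filtration, and we get a homomorphism
\begin{equation}\label{psi}
H^3(\cA,\Z/\ell^n(2))\longrightarrow H^1(U,R^2h_*\Z/\ell^n(2))
\end{equation}
which commutes with base change. The same construction applies to other coefficients and to singular cohomology. For $U=\mathrm{Spec}\,K$, the eigenspaces of $[2]^*$ give a decomposition
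\begin{equation}\label{split}
H^3(A,\Q_\ell(2))=\bigoplus_{b=1}^{3}H^{3-b}(K,H^b(\overline A,\Q_\ell(2))).
\end{equation}

\begin{definition}
(1) We denote by $\psi$ any of the maps obtained from \eqref{psi} by passing to the limit and projecting to $W$. It satisfies $\psi\circ[2]^*=4\psi$. On \eqref{split}, it is $-4$ times the natural projection to $H^1(K,W)$.

\noindent
(2) We put $N=N(A)=\bigl(\varprojlim_n H^3_M(A,\Z/\ell^n(2))\bigr)\otimes\Q$. We let $R=R(A)$ be the $\Q_\ell$-span of the image of $\CH^2(A,1)$ in $H^3(A,\Q_\ell(2))$.

\noindent
(3) For $\ell=p$, put $T=H^1(\overline A,\Z_p(1))=T_p(A^\vee)$ and $V=T\otimes\Q$, so that $H^2(\overline A,\Q_p(2))=\bigwedge^2V$. Let $V^+\subset V$ be the subspace which comes from the multiplicative part of the $p$-divisible group of the semi-stable model of $A^\vee$ over a finite Galois extension. It is $G_K$-stable of dimension $f$, and an open subgroup of the inertia group acts on it by the cyclotomic character. Put $T^+=T\cap V^+$. Let $W^{++}\subset W^+$ be the images of $V^+\otimes V^+$ and $V^+\otimes V$ in $W$.
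\end{definition}

By the Merkurjev-Suslin theorem (\cite{MS}, \cite{SV}), $H^3_M(A,\Z/\ell^n(2))$ injects into the finite group $H^3(A,\Z/\ell^n(2))$. So $N$ is a subspace of $H^3(A,\Q_\ell(2))$, and all the groups in the exact sequence
\begin{equation}\label{coef}
0\to \CH^2(A,1)/\ell^n\to H^3_M(A,\Z/\ell^n(2))\to \CH^2(A)[\ell^n]\to0
\end{equation}
are finite. It follows that $\CH^2(A)[\ell^\infty]$ is cofinitely generated. The inverse limit of \eqref{coef} gives
\begin{equation}\label{NR}
V_\ell\CH^2(A)\simeq N/R,
\end{equation}
compatibly with endomorphisms of $A$. Our results all follow from the next theorem.

\begin{theorem}\label{key}
In both cases {\rm (I)} and {\rm (II)}, the following hold.

\noindent
{\rm (1)} We have $\psi(R)=0$ for every $\ell$.

\noindent
{\rm (2)} If $A$ has good reduction $A_0$ and $\ell\ne p$, then $N=H^3(A,\Q_\ell(2))=H^1(K,H^2(\overline A,\Q_\ell(2)))$. The dimension of this space is $\rho=\mathrm{rank}\,\Pic(A_0)$.

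\noindent
{\rm (3)} If $\ell=p$, then $\dim\psi(N)\ge[K:\Q_p]\dim W^+-9g^4$. If moreover $A$ has good reduction, then $\dim\psi(N)\ge[K:\Q_p]\dim W^{++}$.
\end{theorem}

\subsection{Proof of Theorem \ref{key}}

The first two lemmas are over $\C$. Let $U$ be a smooth connected complex variety. In case (I), let $h\colon\cA\to U$ be an abelian scheme of relative dimension $g\ge3$ with a relatively ample class $\theta$. In case (II), let it be the product of the Jacobians of two families of curves of genus at least $2$. Assume that the map from $U$ to the moduli stack of polarized abelian varieties, resp.\ of pairs of curves, is smooth.

Let $\cH^b$ be the relative de Rham cohomology of $\cA$, with its Hodge filtration $F$ and its connection $\nabla$. Let $\cP\subset\cH^2$ be the primitive part in case (I), and the mixed K\"unneth component in case (II). We use the analytic topology.

\begin{lemma}\label{koszul}
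The sequence of sheaves
$
0\to F^2\cP\xrightarrow{\nabla}\Omega^1_U\otimes F^1\cP\xrightarrow{\nabla}\Omega^2_U\otimes\cP
$
is exact.
\end{lemma}

\begin{proof}
This is the beginning of the step $F^2$ of the filtered de Rham complex of $\cP$. The graded pieces of that complex are complexes of vector bundles with linear differentials. So it is enough to show that the fibers of the pieces $\mathrm{gr}^r$ with $r\ge2$ have no cohomology in degrees $0$ and $1$.

Fix a point of $U$. Let $\mathfrak t$ be the tangent space and $P=\bigoplus P^{a,2-a}$ the fiber of $\mathrm{gr}\,\cP$. The abelian Lie algebra $\mathfrak t$ acts on $P$ through the Kodaira-Spencer map. The sum of the fibers of the $\mathrm{gr}^r$ is the standard complex computing $H^*(\mathfrak t,P)$. The term $P^{a,2-a}\otimes\bigwedge^i\mathfrak t^*$ belongs to $\mathrm{gr}^{a+i}$, and we call $a+i$ its \emph{level}. It suffices to show that $H^i(\mathfrak t,P)$ has level $i$ for $i=0,1$. By the K\"unneth formula, this property passes to external tensor products. In particular it is unaffected by a summand of $\mathfrak t$ which acts trivially.

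In case (I), we may therefore replace $\mathfrak t$ by the space $\fu$ of symmetric maps $H^{1,0}\to H^{0,1}$. This is the nilradical of the Siegel parabolic subalgebra of $\mathfrak{sp}(H^{1,0}\oplus H^{0,1})$. Let $e_1,\dots,e_g$ be the weights of $H^{0,1}$. The roots of $\fu$ are the $e_i+e_j$, and $P$ is the irreducible representation of highest weight $\lambda=e_1+e_2$. Let $\delta=(g,\dots,1)$, and let $s$ be the reflection in $2e_g$. By Kostant's theorem \cite[Theorem 5.14]{Ko}, $H^0(\fu,P)$ and $H^1(\fu,P)$ are irreducible $\mathfrak{gl}_g$-modules of highest weights $\lambda$ and $s(\lambda+\delta)-\delta$. Since $g\ge 3$, the second weight is $e_1+e_2-2e_g$. The coordinates of these two weights add up to $2$ and to $0$. On a cochain of level $r$, the coordinates of any weight add up to $2-2r$. Hence the two levels are $0$ and $1$.

In case (II), it is enough to treat $\mathfrak t=H^1(C,T_C)$ acting on $H^{1,0}(C)\oplus H^{0,1}(C)$, for one curve $C$ of genus at least $2$. Choose a local parameter at each $x\in C$. Let $e_x\in H^{0,1}=(H^{1,0})^*$ and $u_x\in\mathfrak t=H^0(C,\omega_C^2)^*$ be the evaluations at $x$. The $u_x$ span $\mathfrak t$, and $u_x\cdot\omega=\omega(x)e_x$ for $\omega\in H^{1,0}$. So no non-zero $\omega$ is invariant, and $H^0$ has level $0$. A $1$-cocycle of level $2$ is a linear map $c\colon\mathfrak t\to H^{1,0}$ such that
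$$
c(u_y)(x)\,e_x=c(u_x)(y)\,e_y\qquad(x,y\in C).
$$
For fixed $y$, the vectors $e_x$ and $e_y$ are independent for all but finitely many $x$. Thus $c(u_y)=0$ for all $y$, and $c=0$.
\end{proof}

\begin{lemma}\label{betti}
The map $\psi$ kills the class in $H^3(\cA(\C),\C)$ of any element of $\CH^2(\cA,1)$.
\end{lemma}

\begin{proof}
The cycle class factors through Deligne cohomology \cite{Bl}. So it comes from an element $c$ of the hypercohomology group $\mathbb H^3(\cA,\Omega_{\cA}^{\ge2})$.

Filtering forms by their degree along $U$ gives the Katz-Oda spectral sequence \cite{KO}
$$
E_1^{a,b}=\Omega_U^a\otimes F^{2-a}\cH^b\ \Longrightarrow\ R^{a+b}h_*\Omega_{\cA}^{\ge2},\qquad d_1=\nabla.
$$
The operator $[2]^*$ acts on the row $b$ as $2^b$. Hence the sheaves $R^th_*\Omega_{\cA}^{\ge2}$ and the group $\mathbb H^3(\cA,\Omega_{\cA}^{\ge2})$ are sums of generalized eigenspaces of $[2]^*$. We mark the part with eigenvalue $4$ by a subscript. Then $(R^th_*\Omega_{\cA}^{\ge 2})_4$ is the cohomology sheaf in degree $t-2$ of the row $b=2$. Since $\psi\circ[2]^*=4\psi$, we have $\psi(c)=\psi(c_4)$.

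In case (I), we have $\cH^2=\cP\oplus\cO_U\theta$. By Lemma \ref{koszul}, $(R^th_*\Omega_{\cA}^{\ge2})_4$ vanishes for $t\le2$, and for $t=3$ it is the sheaf of the $\eta\otimes\theta$ with $\eta$ a closed $1$-form. By the Leray spectral sequence, $c_4$ is determined by a global section $\eta\otimes\theta$ of this sheaf. We may view $\eta$ in $\mathbb H^1(U,\Omega_U^{\ge1})$ and $\theta$ in $\mathbb H^2(\cA,\Omega_{\cA}^{\ge1})$, and then $c_4=\pm(h^*\eta\cup\theta)_4$. The class $h^*\eta\cup\theta$ is killed by $\psi$, because $\theta$ vanishes in $W$.

In case (II), the automorphism $\sigma=(-1,1)$ of $\cA$ acts as $-1$ on $W$. So we may also replace $c_4$ by its component on which $\sigma^*=-1$. The $(-1)$-eigenspace of $\sigma^*$ on $\cH^2$ is $\cP$. By Lemma \ref{koszul}, the corresponding part of $(R^th_*\Omega_{\cA}^{\ge2})_4$ vanishes for $t\le3$. So this component is zero.
\end{proof}

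The next two lemmas construct elements of $N$. They hold for any abelian variety $A$ over $K$ of dimension $g\ge2$.

\begin{lemma}\label{boundary}
Suppose that $A$ has good reduction $A_0$ and that $\ell\neq p$. Then $\dim N\ge\mathrm{rank}\,\Pic(A_0)$.
\end{lemma}

\begin{proof}
Let $\cA$ be the abelian scheme over $\cO_K$ which extends $A$, and $i\colon A_0\to\cA$ the inclusion. The localization sequence \cite{Le} gives an exact sequence
\begin{equation}\label{loc}
H^3_M(A,\Z/\ell^n(2))\xrightarrow{\ \partial\ }\Pic(A_0)/\ell^n\xrightarrow{\ i_*\ }\CH^2(\cA)/\ell^n.
\end{equation}
Saito and Sato \cite{SS} proved that, for a smooth projective $\cO_K$-scheme $\mathcal X$ of relative dimension $g$, the cycle map $\CH^g(\mathcal X)/\ell^n\to H^{2g}(\mathcal X,\Z/\ell^n(g))$ is bijective. By proper base change, $i^*$ is therefore injective on $\CH^g(\cA)/\ell^n$. As $A_0$ is a principal divisor, $i^*i_*=0$. Thus
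\begin{equation}\label{div}
i_*\CH^{g-1}(A_0)\subset\ell^n\CH^g(\cA).
\end{equation}

Let $\theta$ be an ample class on $\cA$ and $m$ the addition map. Put $\Theta=(m^*\theta-p_1^*\theta-p_2^*\theta)^2$ in $\CH^2(\cA\times_{\cO_K}\cA)$. This correspondence maps $\CH^g(\cA)$ to $\CH^2(\cA)$ and $\CH^{g-1}(A_0)$ to $\Pic(A_0)$, and it commutes with $i_*$. By \eqref{loc} and \eqref{div}, the image of $\partial$ contains the classes $\Theta_*(\theta^{g-2}D)$ for all $D\in\Pic(A_0)$.

On the geometric $\ell$-adic cohomology of $A_0$, the map $\theta^{g-2}\colon H^2\to H^{2g-2}$ is bijective. So is $\Theta_*\colon H^{2g-2}\to H^2$, since $\Theta$ is the square of a non-degenerate tensor in $H^1\otimes H^1$. The group $\Pic(A_0)$ is finitely generated, and it injects into $H^2$ modulo torsion. Hence the classes $\Theta_*(\theta^{g-2}D)$ form a subgroup of finite index in $\Pic(A_0)$. So the cokernel of $\partial$ has order bounded independently of $n$. Taking the limit of these maps of finite groups, we obtain a surjection $N\to\Pic(A_0)\otimes\Q_\ell$.
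\end{proof}

We shall use the following bound twice. Let $G$ be a compact $p$-adic Lie group and $D$ a cofinitely generated $p$-primary discrete $G$-module. Then $H^1(G,D)$ is cofinitely generated and
\begin{equation}\label{Lie}
\cork_pH^1(G,D)\le\dim G\cdot\cork_pD.
\end{equation}
Indeed, $G$ has an open subgroup with $\dim G$ topological generators, and a cocycle is determined by its values on generators.

\begin{lemma}\label{soule}
Let $\ell=p$, and regard $H^1(K,\bigwedge^2V)$ as a summand of $H^3(A,\Q_p(2))$ by \eqref{split}. Then $N$ contains the image of $H^1(K,V^+\otimes V^+)$. It also contains the image of a subspace of $H^1(K,V^+\otimes V)$ of codimension at most $8g^4$.
\end{lemma}

\begin{proof}
We first claim that, for any finite extension $K'/K$, the image of $H^1(K',T^+)$ in $H^1(K',T)$ lies in the image of the Kummer map on $\varprojlim A^\vee(K')/p^n$. All Hodge-Tate weights of $(V^+)^*(1)$ are zero, so its $H^1_e$ vanishes. By duality \cite[Proposition 3.8]{BK}, we get $H^1(K',V^+)=H^1_g(K',V^+)$. Furthermore, $H^1_g(K',V)$ is spanned by the Kummer image \cite[Example 3.11]{BK}. The quotient of $H^1(K',T)$ by the Kummer image is the Tate module of $H^1(K',A^\vee)$, which has no torsion. The claim follows.

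Let $T'$ be $T^+$ or $T$, with a basis $y_1,\dots,y_s$, and put $M=T^+\otimes T'$. Let $K_n$ be the smallest extension of $K$ over which $T'/p^n$ and $\mu_{p^n}$ are constant, and put $G=\Gal(\bigcup K_n/K)$. Let $S$ be the image of
$$
\varprojlim_n H^1(K_n,M)\longrightarrow H^1(K,M),
$$
where the limit is taken under corestriction. By local Tate duality and inflation-restriction, the Pontryagin dual of $H^1(K,M)/S$ is $H^1(G,D)$, where $D=\Hom(M,\mu_{p^\infty})$. If $T'=T$, then $\dim G\le4g^2$ and $\cork_pD\le2g^2$, so $H^1(K,M)/S$ has rank at most $8g^4$ by \eqref{Lie}. If $T'=T^+$, some inertia element acts on both $T^+$ and $\mu_{p^\infty}$ as a scalar $u\ne1$. It is central in $G$ and acts on $D$ as $u^{-1}$. So $H^1(G,D)$ is killed by $u-1$, and $S$ has finite index.

It remains to show that the image $\bar c\in H^1(K,\bigwedge^2T)$ of any $c\in S$ gives an element of $N$. Since $T'/p^n$ is constant over $K_n$, the basis $(y_i)$ gives isomorphisms
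$$
\varprojlim_nH^1(K_n,M)=\varprojlim_nH^1(K_n,M/p^n)\simeq\varprojlim_nH^1(K_n,T^+/p^n)^{s}=\varprojlim_nH^1(K_n,T^+)^{s}.
$$
Let $\kappa$ be the Kummer map modulo $p^n$. By these isomorphisms and the claim, there are points $x_{i,n}\in A^\vee(K_n)$ such that
\begin{equation}\label{cores}
\bar c\equiv\sum_i\mathrm{cor}_{K_n/K}\bigl(\kappa(x_{i,n})\wedge y_i\bigr)\pmod{p^n}.
\end{equation}
View $x_{i,n}$ in $\Pic(A_{K_n})=H^2_M(A_{K_n},\Z(1))$. Its \'etale class modulo $p^n$ vanishes on $\overline A$, and gives $\pm\kappa(x_{i,n})$ in $H^1(K_n,T/p^n)$. Since $A$ has a rational point, $y_i$ modulo $p^n$ lifts to a class $\tilde y_i$ in $H^1(A_{K_n},\mu_{p^n})=H^1_M(A_{K_n},\Z/p^n(1))$. Let $z_n\in H^3_M(A,\Z/p^n(2))$ be the push-forward of $\sum_ix_{i,n}\cdot\tilde y_i$.

The Hochschild-Serre spectral sequence is compatible with products and corestriction. So, by \eqref{cores} and after a change of sign if necessary, $z_n$ vanishes on $\overline A$ and gives $\bar c$ modulo $p^n$ in $H^1(K,\bigwedge^2T/p^n)$. The elements of $H^3_M(A,\Z/p^n(2))$ with these two properties form an inverse system of non-empty finite sets. An element of its limit defines an element of $N$ whose component of index $b=2$ in \eqref{split} is $\bar c$. This component belongs to $N$, because $N$ is stable under $[2]^*$.
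\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
(1) Let $z\in\CH^2(A,1)$. The element $z$, together with $(A,\theta)$ or with the two curves, is defined over a finitely generated subfield of $K$. Hence these data extend over a smooth geometrically connected variety $U$ over a number field $E$, and are recovered by a map $\mathrm{Spec}\,K\to U$ with dense image. By genericity, $U$ dominates a component of the moduli stack. After shrinking $U$, the map to the moduli stack is smooth.

The class $\psi(z)\in H^1(K,W)$ is the pull-back of a class $\xi\in H^1(\pi_1(U),W)$. Choose an embedding $E\subset\C$. By Lemma \ref{betti} and the comparison theorem, $\xi$ restricts to zero on $\pi_1(U_\C)$. So $\xi$ is inflated from $H^1(E,W^{\pi_1(U_\C)})$. By dominance, the fundamental group of $U(\C)$ maps onto a subgroup of finite index in that of a component of the moduli stack. Its image is thus Zariski dense in $\mathrm{Sp}_{2g}$, resp.\ in $\mathrm{Sp}_{2g_1}\times\mathrm{Sp}_{2g_2}$. As $W$ is a non-trivial irreducible representation of this group, it has no invariants. Hence $\xi=0$.

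(2) The terms $b=1$ and $b=3$ of \eqref{split} vanish, by local duality and because the Frobenius weights are odd. The representation $H^2(\overline A,\Q_\ell(2))$ has no invariants, and $H^2(\overline A,\Q_\ell(1))$ is self-dual. So the local Euler characteristic formula and local duality give
\begin{equation}\label{euler}
\dim H^1(K,H^2(\overline A,\Q_\ell(2)))=\dim H^2(\overline A,\Q_\ell(1))^{G_K}.
\end{equation}
The right side is $\rho$ by Tate's theorem \cite{Ta}. Lemma \ref{boundary} now gives the assertion.

(3) We have $\dim H^1(K,W^+)\ge[K:\Q_p]\dim W^+$ by the Euler characteristic formula. The kernel of $V^+\otimes V\to W^+$ has dimension at most $2g^2$, and hence so has its $H^2$. This bounds the cokernel of $H^1(K,V^+\otimes V)\to H^1(K,W^+)$. The kernel of $H^1(K,W^+)\to H^1(K,W)$ has dimension at most $\dim W\le2g^2$. Since $8g^4+4g^2\le9g^4$, the first inequality follows from Lemma \ref{soule}.

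The space $W^{++}$ is $\bigwedge^2V^+$ in case (I). In case (II) it is $V_1^+\otimes V_2^+$, where $V^+=V_1^+\oplus V_2^+$. In both cases it is a direct summand of $V^+\otimes V^+$. By Lemma \ref{soule}, $\psi(N)$ therefore contains the image of $H^1(K,W^{++})$. If $A$ has good reduction, then $W/W^{++}$ is crystalline and its Frobenius eigenvalues have weight $-2$. It has no invariants, so $H^1(K,W^{++})$ injects into $H^1(K,W)$. This gives the second inequality.
\end{proof}

\subsection{Proofs of Theorems \ref{good}, \ref{tower} and \ref{curves}}

The following lemma takes us from codimension two to codimension $j$.

\begin{lemma}\label{lefschetz}
In case {\rm (I)}, there is an integer $a\ne0$ with the following property. Let $L/K$ be any extension and $2\le j\le g$. If $x\in\CH^2(A_L)$ satisfies $[2]^*x=4x$ and $\theta^{j-2}x=0$, then $ax=0$.
\end{lemma}

\begin{proof}
By Deninger and Murre \cite{DM}, the rational Chow motive of $A$ is a sum of motives $h^b(A)$ on which $[2]^*=2^b$. Put $Q(X)=\prod_{b\ne2}(X-2^b)$, where $0\le b\le 2g$. Then $Q([2]^*)$ is a non-zero multiple of the projector onto $h^2(A)$. By K\"unnemann \cite{Ku}, multiplication by $\theta^{g-2}$ is an isomorphism from $h^2(A)$ to a Tate twist of $h^{2g-2}(A)$. Clearing denominators and torsion, we find an integral correspondence $\beta$ over $K$ and an integer $a'\ne0$ such that
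$$
\beta\circ\theta^{g-2}\circ Q([2]^*)=a'Q([2]^*).
$$
We may take $a=a'Q(4)$.
\end{proof}

Let $D_\ell(A)$ be the image of the eigenspace $\{x\in N\mid[2]^*x=4x\}$ under the maps
$$
N\to H^3_M(A,\Q_\ell/\Z_\ell(2))\to\CH^2(A)[\ell^\infty].
$$
It is a divisible group of finite corank on which $[2]^*=4$. By \eqref{NR} and Theorem \ref{key} (1), its corank is at least $\dim\psi(N)$. In case (I), multiplication by $\theta^{j-2}$ has finite kernel on $D_\ell(A)$ by Lemma \ref{lefschetz}. Therefore
\begin{equation}\label{lower}
\cork_\ell\CH^j(A)\ge\dim\psi(N)\qquad(2\le j\le g).
\end{equation}

\begin{proof}[Proof of Theorem \ref{good}]
Let $\ell\ne p$. Frobenius acts on $H^1(\overline A,\Q_\ell)$ as a semisimple symplectic similitude. So it fixes a subspace of $H^2(\overline A,\Q_\ell(1))$ of dimension at least $g$, and $\rho\ge g$.

By Theorem \ref{key} (2), the kernel of $\psi$ on $N$ is the line $\theta\cup H^1(K,\Q_\ell(1))$. This line lies in $R$, as it is spanned by the product of $\theta$ and a uniformizer of $K$. By Theorem \ref{key} (1), it equals $R$. Thus $N/R\simeq\psi(N)$ has dimension $\rho-1$. Assertion (1) follows from \eqref{NR}. Assertion (2) follows from \eqref{lower} and Theorem \ref{key} (3), since $\dim W^{++}=f(f-1)/2$.
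\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
The image of $V^+\otimes V$ in $\bigwedge^2V$ has dimension $f(4g-f-1)/2$. So $\dim W^+\ge f(4g-f-1)/2-1$, and (1) follows from \eqref{lower} and Theorem \ref{key} (3). For (2), we replace $K$ by a finite extension inside $L$, so that $L/K$ is Galois and $\Gamma=\Gal(L/K)$ is a pro-$p$ group.

\medskip
\noindent
{\bf The prime-to-$p$ part :}
All finite subextensions of $L/K$ have $p$-power degree. Hence $\CH^j(A)[\ell^\infty]$ injects into $\CH^j(A_L)$ for $\ell\ne p$, and Theorem \ref{good} applies.

\medskip
\noindent
{\bf The $p$-part :}
Let $\Lambda$ be the image of $H^2(\overline A,\Z_p(2))$ in $W$. The construction \eqref{psi} gives a map
$$
H^3_M(A_L,\Q_p/\Z_p(2))\longrightarrow H^1(L,W/\Lambda).
$$
Any $z\in\CH^2(A_L,1)$ is defined over a finite extension of $K$, where $\psi(z)=0$ by Theorem \ref{key} (1). So this map kills $\CH^2(A_L,1)\otimes\Q_p/\Z_p$. By the direct limit of \eqref{coef}, it induces a map
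$$
\psi_L\colon\CH^2(A_L)[p^\infty]\longrightarrow H^1(L,W/\Lambda).
$$

Let $K'$ be a finite subextension of $L/K$, and let $D$ be the image of $D_p(A_{K'})$ in $\CH^2(A_L)$. Then $\psi_L(D)$ is the image of $\psi(N(A_{K'}))$ under
$$
H^1(K',W)\longrightarrow H^1(K',W/\Lambda)\longrightarrow H^1(L,W/\Lambda).
$$
The kernel of the first map is a lattice. The kernel of the second is $H^1(\Gal(L/K'),(W/\Lambda)^{G_L})$, whose corank is at most $\dim\Gamma\cdot\dim W$ by \eqref{Lie}. By Theorem \ref{key} (3), we obtain
$$
\cork_pD\ge[K':\Q_p]\dim W^+-9g^4-\dim\Gamma\cdot\dim W.
$$
By Lemma \ref{lefschetz}, the subgroup $\theta^{j-2}D$ of $\CH^j(A_L)$ has the same corank as $D$. If $f>0$, then $W^+\ne0$, and the bound tends to infinity with $[K':K]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Rational correspondences act on the spaces $V_\ell\CH^j$, which are thus defined for Chow motives. The motive of $C_i$ is the sum of the unit motive, $h^1(J_i)$ and the Lefschetz motive. We have $\CH^2(C_i)=0$, and $V_\ell\CH^1(C_i)=0$ by Mattuck's theorem. Hence
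$$
V_\ell\CH_0(C_1\times C_2)=V_\ell\CH^2(h^1(J_1)\otimes h^1(J_2)).
$$
Put $A=J_1\times J_2$ and $\sigma=(-1,1)$. The right side is the part of $V_\ell\CH^2(A)=N/R$ on which $[2]^*=4$ and $\sigma^*=-1$. The corresponding part of $H^3(A,\Q_\ell(2))$ is mapped isomorphically onto $H^1(K,W)$ by $\psi$. By Theorem \ref{key} (1), it follows that $V_\ell\CH_0(C_1\times C_2)\simeq\psi(N)$.

For $\ell\ne p$, this space is $H^1(K,W)$ by Theorem \ref{key} (2). As in \eqref{euler}, its dimension is that of $W(-1)^{G_K}$, which is the rank of $\Hom(J_{1,0},J_{2,0})$ by \cite{Ta}. For $\ell=p$, we apply Theorem \ref{key} (3) with $\dim W^{++}=f_1f_2$.
\end{proof}

\begin{remark}
The assumptions on the dimension and on the genera are needed for Lemma \ref{koszul}. For $g=2$, Kostant's theorem gives the weight $e_1-3e_2$ for $H^1(\fu,P)$. This has level $2$, and the argument fails. Theorem \ref{curves} itself is false in genus one: take two elliptic curves with the same good reduction and with algebraically independent $j$-invariants. The group $\Hom(J_{1,0},J_{2,0})$ is then non-zero, while the prime-to-$p$ torsion of $\CH_0$ of their product is finite by \cite{Sp}.
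\end{remark}

\end{document}
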